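\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\rk}{rank}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PSL}{\mathrm{PSL}_2(\mathbb{F}_p)}
\newcommand{\SU}{\mathrm{SU}(2)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\title{Strong convergence in groups of bounded rank:\\ polynomials in sparse deterministic matrices and iid Haar elements}
\author{Claude}
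\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a finite graph whose edges carry independent Haar elements of a compact group $G$, and let $\pi$ be an irreducible representation of $G$ of dimension $d$. We compare the norm of a linear combination of the resulting unitaries, with deterministic matrix coefficients, to the norm of its free counterpart. Our main technical result turns a bound of order $d^{1-c}$ on the number of outliers into the absence of outliers, as soon as the girth of $X$ exceeds a constant independent of $d$. For $G=\PSL$ we deduce that on a \emph{fixed} graph of girth $n$ the norm exceeds its free value by $O(\ln n/n)$ at most, in all nontrivial irreducible representations at once, when $p$ goes to infinity. Thus the strong convergence conjecture for random generators of $\PSL$ holds, to any given accuracy, after passing to a subgroup of finite index that does not depend on $p$. For $G=\SU$ we obtain strong convergence when the girth dominates $\ln\ln\ln d$. As applications, we construct infinite families of Galois covers of a fixed closed hyperbolic surface with $\lambda_1\geq 1/4-\eps$, and near-Ramanujan graphs of logarithmic girth in every degree, in deterministic polynomial time.
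\end{abstract}

\section{Introduction}

Random unitary matrices are said to converge strongly when the norm of every polynomial in them tends to the norm of the same polynomial in free Haar unitaries. Following the work of Haagerup and Thorbj\o rnsen \cite{HT} on Gaussian matrices, this was proved for Haar unitary matrices of size $N$ by Collins and Male \cite{CM}. Parraud \cite{Par} made their theorem quantitative and allowed matrix coefficients of size almost $N^{1/3}$, a range which Chen, Garza-Vargas and van Handel \cite{CGV} extended to $e^{o(N)}$. Bordenave and Collins \cite{BC} treated random permutations, which led Hide and Magee \cite{HM} to hyperbolic surfaces with nearly optimal spectral gap. Magee and de la Salle \cite{MS} showed that one may also send Haar unitaries into representations of very large dimension. All these results need the rank of the ambient group to go to infinity.

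Much less is known when the rank is bounded and only the representation grows. The two basic examples are $\PSL$ with $p\to\infty$, and $\SU$. In the first, a pair of random generators contains only $O(\ln d)$ random bits, where $d$ is the dimension of the representation. Strong convergence is nevertheless expected, see the numerical evidence in \cite{RS} and the surveys \cite{Mag,vH}. Bourgain and Gamburd \cite{BG} proved that there is a spectral gap, and this has been widely generalized \cite{BGGT,BB}, but the gap obtained in this way is far from optimal. For $\SU$, even the existence of a gap for almost every tuple is a conjecture of Gamburd, Jakobson and Sarnak \cite{GJS,PS}. In both cases the trace method shows that few eigenvalues lie outside the free spectrum, in the spirit of Sarnak and Xue \cite{SX}. The difficulty is to show that there are none.

We overcome this difficulty when the random elements are placed on the edges of a graph of large girth. Let $X=(V,E)$ be a finite simple graph. A \emph{weight} on $X$ is a family of matrices $a_{xy}\in\M_M(\C)$, indexed by $x,y\in V$, which vanish unless $x=y$ or $x\sim y$, and satisfy
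\begin{equation}\label{normal}
a_{yx}=a_{xy}^*,\qquad \max_{x}\sum_{y}\norm{a_{xy}}\leq 1 .
\end{equation}
Given independent Haar elements $U_{xy}=U_{yx}^{-1}$ of a compact group $G$, one for each edge, we put $U_{xx}=1$ and study
\begin{equation}\label{model}
A_\pi=\sum_{x,y\in V}E_{xy}\otimes a_{xy}\otimes\pi(U_{xy}),
\end{equation}
where the $E_{xy}$ are matrix units. We write $\rho$ for the norm of the same expression with free Haar unitaries in place of the $\pi(U_{xy})$.

\begin{theorem}\label{main}
Let the following objects be given:
\begin{itemize}
\item an even integer $n\geq2$, a graph $X$ of girth at least $n+2$, a weight on $X$, and $D=M|V|$,
\item a compact group $G$ and an irreducible unitary representation $\pi$ of dimension $d$,
\item a number $\eps\in(0,1/2]$ and an integer $J\geq1$ such that
\begin{equation}\label{hyp}
320\,J\,n\,(1+\eps)^{-n}\leq\eps^4 .
\end{equation}
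\end{itemize}
Let $\NN(t)$ be the number of eigenvalues of $A_\pi$ larger than $t$. For $K>0$, set $\beta=16\eps^{-4}D^4K/d$. Then
$$\P\Big(\NN(\rho+\eps)\leq K\ \text{ and }\ \NN(\rho+2\eps)\geq1\Big)\leq K\beta^J .$$
If moreover $(3/2)^J\geq\log_2 d$, this probability is also at most $3\sqrt\beta$.
\end{theorem}

We comment briefly on this statement.
\begin{itemize}
\item If there are at most $K=d^{1-c}$ outliers, a bounded value of $J$ is enough. Condition \eqref{hyp} then involves neither $d$ nor the size of the graph.
\item The group enters only through Schur's lemma. Some hypothesis on the number of outliers is to be expected, since there are irreducible representations in which no bounded number of random elements has a spectral gap \cite{LMR}.
\item The closest earlier results are those of Mohanty, O'Donnell and Paredes \cite{MOP} on random signings, extended to matrix coefficients by O'Donnell and Wu \cite{OW}. Their trace method requires the graph to be almost a tree up to a radius much larger than the square of $\ln\ln$ of the size of the matrix. It therefore says nothing about a fixed graph as $d\to\infty$.
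\end{itemize}

For $\PSL$ the hypothesis on the number of outliers holds in every nontrivial irreducible representation, and we get the following.

\begin{theorem}\label{psl}
Let $X$, $n$ and $D$ be as in Theorem \ref{main}, and let $G=\PSL$, where $p\geq(nD)^{n^2}$ is prime. With probability at least $1-6p^{-1/2}\ln p$, every nontrivial irreducible representation $\pi$ of $G$ satisfies
$$\norm{A_\pi}\leq\rho+\frac{40\ln n}{n}.$$
\end{theorem}

To pass to arbitrary polynomials, let $\F_r$ be the free group of rank $r$ and $u=(u_1,\dots,u_r)$ its generators in the regular representation. Let $\sigma=(\sigma_1,\dots,\sigma_r)$ be permutations of a finite set $V$. The \emph{girth} of $\sigma$ is the length of the shortest nontrivial reduced word with a fixed point. With $U_{i,x}$ independent Haar elements of $G$, we define the unitaries
$$W_i^\pi=\sum_{x\in V}E_{\sigma_i(x),x}\otimes\pi(U_{i,x}),\qquad 1\leq i\leq r .$$

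\begin{theorem}\label{strong}
Let $P$ be a polynomial with matrix coefficients in $r$ unitaries and their adjoints.
\begin{itemize}
\item Let $G=\PSL$. For every $\eps>0$ there is $n_0=n_0(P,\eps)$ such that, for any fixed $\sigma$ of girth at least $n_0$,
$$\lim_{p\to\infty}\P\Big(\max_{\pi}\big|\norm{P(W^\pi)}-\norm{P(u)}\big|>\eps\Big)=0,$$
where $\pi$ runs over the nontrivial irreducible representations.
\item Let $G=\SU$ and let $\pi_d$ be its irreducible representation of dimension $d$. Let $\sigma$ depend on $d$ in such a way that its girth divided by $\ln\ln\ln d$ tends to infinity, and $|V|\leq\exp((\ln d)^{1/3})$. Then $\norm{P(W^{\pi_d})}$ converges to $\norm{P(u)}$ in probability.
\end{itemize}
\end{theorem}

The conjectures recalled above correspond to $|V|=1$, and we do not prove them. What we prove for $\PSL$ is their version up to finite index. Below, $\norm{P}_{\mathcal H}$ is the norm of $P$ in a representation $\mathcal H$ of $\F_r$, and $\ell^2_0$ denotes functions of mean zero.

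\begin{cor}\label{normalsub}
Let $r\geq2$, let $P$ be as above and let $\eps>0$. There is a subgroup $\Lambda$ of finite index in $\F_r$ with the following property. With probability tending to $1$ as $p\to\infty$, a uniformly random homomorphism $\Lambda\to\PSL$ is onto, and its kernel $\Lambda'$ satisfies
\begin{equation}\label{temp}
\norm{P}_{\ell^2_0(\F_r/\Lambda')}\leq\norm{P(u)}+\eps .
\end{equation}
Moreover, $\Lambda$ has a decreasing sequence of normal subgroups of finite index, with trivial intersection, which all satisfy \eqref{temp}.
\end{cor}

Selberg's conjecture asserts that the congruence covers of the modular surface, which are Galois covers, satisfy $\lambda_1\geq1/4$. The best known bound is $975/4096$ \cite{KS}. To our knowledge, no larger gap was known for any infinite family of Galois covers of a fixed surface. The covers in \cite{HM,LM} are not Galois.

\begin{cor}\label{surface}
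Let $S$ be a closed connected orientable hyperbolic surface and let $\eps\in(0,1/4)$. There is a finite cover $S'$ of $S$ such that, for every large prime $p$, $S'$ has a connected Galois cover $S_p$ with group $\PSL$ whose Laplacian has the same eigenvalues in $[0,1/4-\eps)$ as that of $S$, with the same multiplicities.

In particular, there are $c_\eps>0$ and closed hyperbolic surfaces of arbitrarily large genus $g$ with $\lambda_1\geq1/4-\eps$ and at least $c_\eps g$ isometries.
\end{cor}

Paredes \cite{Pa} gave a randomized construction of near-Ramanujan graphs of logarithmic girth in every degree, and a deterministic one whose girth is of order the square root of the logarithm of the size. Since our graph $X$ is fixed, we can remove this loss.

\begin{cor}\label{graphs}
Let $\Delta\geq3$ and $\eps>0$. There is a deterministic algorithm which, given a large prime $p$, outputs in time polynomial in $p$ a $\Delta$-regular graph on $N=\Theta(p^3)$ vertices such that:
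\begin{itemize}
\item all its eigenvalues but one have modulus at most $2\sqrt{\Delta-1}+\eps$,
\item its girth is at least $(1/3-\eps)\log_{\Delta-1}N$,
\item $\PSL$ acts on it freely, with a number of orbits that does not depend on $p$.
\end{itemize}
\end{cor}

Section \ref{frame} fixes notation and recalls the results that we quote. Section \ref{prelim} contains an exact identity for outlying eigenvectors, a study of the deletion of one edge, and the bounds on the number of outliers. Theorem \ref{main} is proved in Section \ref{proofmain}, and the other statements in Section \ref{proofcor}.

\section{Framework and standard properties}\label{frame}

\subsection{Results on free groups and random graphs}

The following results are used only in Section \ref{proofcor}. The first is Pisier's form of the linearization trick.

\begin{theorem}[\cite{Pis}]\label{pisier}
Let $P$ be a matrix over $\C[\F_r]$ and let $\eps>0$. Then $P=L_1\cdots L_m$ for some rectangular matrices $L_j$ over $\C[\F_r]$ of degree at most one, with $\prod_j\norm{L_j(u)}\leq\norm{P(u)}+\eps$.
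\end{theorem}

\begin{prop}\label{base}
Let $n\geq1$ and $\eps>0$.
\begin{itemize}
\item Given finitely many matrices $P$ over $\C[\F_r]$, with $r\geq2$, there is an action of $\F_r$ on a finite set $V$, of girth at least $n$, such that $\norm{P}_{\ell^2_0(V)}\leq\norm{P(u)}+\eps$ for each of them.
\item Given $\Delta\geq3$, there is a $\Delta$-regular graph of girth at least $n$ all of whose eigenvalues but one have modulus at most $2\sqrt{\Delta-1}+\eps$.
\end{itemize}
\end{prop}

\begin{proof}
For uniformly random permutations, respectively a uniformly random regular graph, the spectral bound holds with probability tending to one by \cite{BC}, respectively \cite{Fr}. The numbers of cycles of each length less than $n$ converge jointly to independent Poisson variables \cite{DJPP,Bol}. Hence the girth condition holds with probability bounded away from zero.
\end{proof}

\begin{theorem}[Louder and Magee \cite{LM}]\label{limit}
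Let $\Gamma$ be the fundamental group of a closed orientable hyperbolic surface. There are homomorphisms $\varphi_k:\Gamma\to\F_2$ such that, for every $z\in\C[\Gamma]$,
$$\limsup_{k\to\infty}\norm{\varphi_k(z)}_{\ell^2(\F_2)}\leq\norm{z}_{\ell^2(\Gamma)}.$$
\end{theorem}

The same inequality then holds for matrices over $\C[\Gamma]$. Indeed, it says that the $\varphi_k$ define a $*$-homomorphism from the reduced $\mathcal C^*$-algebra of $\Gamma$ to the quotient of a product of $\mathcal C^*$-algebras by their direct sum, and $*$-homomorphisms are completely contractive.

\subsection{Notations and random matrix model}

We write $A=A_\pi$ when $\pi$ is fixed. It acts on functions $f:V\to\C^M\otimes\C^d$, and $\norm{A}\leq1$ by \eqref{normal} and Schur's test. An element of $\M_M(\C)$ is understood to act on the first tensor factor. We set $b_{xy}=a_{xy}\otimes\pi(U_{xy})$.

\begin{defi}
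Let $e=\{x,y\}$ be an edge.
\begin{itemize}
\item $\Pi_e$ is the projection onto functions supported on $\{x,y\}$.
\item $B_e=E_{xy}\otimes b_{xy}+E_{yx}\otimes b_{yx}$, and $A^e=A-B_e$. Thus $B_e=\Pi_eB_e\Pi_e$, $\norm{B_e}\leq1$, and $A^e$ is independent of $U_{xy}$.
\item $\NN_e(t)$ is the number of eigenvalues of $A^e$ larger than $t$.
\item $\widetilde A$ is the operator with coefficients $a_{xy}$ on the $\C^M$-valued $\ell^2$ space of the universal cover of $X$. If $X$ is not connected, we take one tree for each component.
\item $\tilde e=\{\tilde x,\tilde y\}$ is a lift of $e$, and $\widetilde A^e$ is obtained from $\widetilde A$ by deleting this single lift.
\end{itemize}
\end{defi}

Replacing the $\pi(U_{xy})$ in \eqref{model} by free Haar unitaries gives a direct sum of copies of $\widetilde A$. Hence $\rho=\Vert\widetilde A\Vert\leq1$. Since $\widetilde A^e$ is a direct sum of compressions of $\widetilde A$, we also have $\Vert\widetilde A^e\Vert\leq\rho$.

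A walk may stay at a vertex $x$ for a step, with coefficient $a_{xx}$. The product of the $U_{xy}$ along a walk $\gamma$ is denoted by $U_\gamma$, and depends only on the homotopy class of $\gamma$.

Finally, if $\pi$ is irreducible and $U$ is Haar distributed, Schur's lemma gives
\begin{equation}\label{schur}
\E\big[\tr\big(Y\pi(U)Y'\pi(U)^*\big)\big]=\frac{\tr Y\,\tr Y'}{d},\qquad Y,Y'\in\M_d(\C).
\end{equation}

\section{Preliminaries}\label{prelim}

\subsection{An identity for outlying eigenvectors}

Fix $\eps\in(0,1/2]$ and $\lambda\in[\rho+\eps,1]$. Let $R=(\lambda-\widetilde A)^{-1}$, with blocks $R(v,w)\in\M_M(\C)$. For a vertex $x$ and an edge $e=\{x,y\}$, define
$$R_x=R(\tilde x,\tilde x),\qquad g_{xy}=(\lambda-\widetilde A^e)^{-1}(\tilde x,\tilde x),$$
$$H_x=\sum_vR(v,\tilde x)^*R(v,\tilde x),\qquad H_{xy}=\sum_{v\text{ on the side of }\tilde y}R(v,\tilde x)^*R(v,\tilde x).$$
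The last sum runs over the component of $\tilde y$ in the tree with $\tilde e$ deleted. These matrices are deterministic and do not depend on the choice of lifts.

\begin{lemma}\label{green}
We have $\norm{g_{xy}}\leq\eps^{-1}$, $\Vert g_{xy}^{-1}\Vert\leq2$ and $0\leq H_{xy}\leq H_x\leq\eps^{-2}$. Moreover,
\begin{align}
R_x^{-1}&=\lambda-a_{xx}-\sum_{z\sim x}a_{xz}g_{zx}a_{zx},& g_{xy}^{-1}&=R_x^{-1}+a_{xy}g_{yx}a_{yx},\label{rec1}\\
H_x&=R_x^2+\sum_{y\sim x}H_{xy},& H_{xy}&=g_{xy}a_{xy}(H_y-H_{yx})a_{yx}g_{xy}.\label{rec2}
\end{align}
\end{lemma}

\begin{proof}
Both resolvents lie between $1/2$ and $1/\eps$ as self-adjoint operators, and $H_x=R^2(\tilde x,\tilde x)$. This gives the bounds. The identities \eqref{rec1} are the Schur complement formula at $\tilde x$, and the first identity in \eqref{rec2} is a partition of the tree. If $v$ is on the side of $\tilde y$, the resolvent identity between $\widetilde A$ and $\widetilde A^e$ gives $R(v,\tilde x)=R(v,\tilde y)a_{yx}g_{xy}$. The sum of $R(v,\tilde y)^*R(v,\tilde y)$ over these $v$ is $H_y-H_{yx}$, which proves the last identity.
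\end{proof}

The next identity is deterministic and needs no assumption on the girth. The vectors $\psi_{xy}$ are the usual non-backtracking amplitudes of an eigenvector, see \cite{AS,BC}. The feature that we need is that every term on the right of \eqref{sumrule} pairs two opposite amplitudes across an edge, and that there is no diagonal term.

\begin{prop}\label{identity}
Suppose that $Af=\lambda f$. For $x\sim y$, set
$$\psi_{xy}=f(x)-g_{xy}b_{xy}f(y),\qquad \Theta_{xy}=g_{xy}^{-1}(H_x-2H_{xy})a_{xy}.$$
Then $\norm{\Theta_{xy}}\leq2\eps^{-2}\norm{a_{xy}}$ and, summing over ordered pairs of neighbours,
\begin{equation}\label{sumrule}
\norm{f}^2=\sum_{x\sim y}\Re\big\langle(\Theta_{xy}\otimes\pi(U_{xy}))\psi_{yx},\psi_{xy}\big\rangle .
\end{equation}
\end{prop}

\begin{proof}
The bound on $\Theta_{xy}$ follows from $-H_x\leq H_x-2H_{xy}\leq H_x$. Set
$$s_{xy}=b_{xy}\psi_{yx}=b_{xy}f(y)-a_{xy}g_{yx}a_{yx}f(x),\qquad s_x=\sum_{y\sim x}s_{xy},\qquad t_{xy}=s_x-s_{xy}.$$
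The eigenvalue equation at $x$ and \eqref{rec1} give
$$s_x=R_x^{-1}f(x),\qquad t_{xy}=g_{xy}^{-1}f(x)-b_{xy}f(y)=g_{xy}^{-1}\psi_{xy}.$$
The unitary $\pi(U_{yx})$ commutes with $\M_M(\C)$, and $s_{yx}=b_{yx}\psi_{xy}$. So by \eqref{rec2},
$$\langle H_{xy}t_{xy},t_{xy}\rangle=\langle(H_y-H_{yx})a_{yx}\psi_{xy},a_{yx}\psi_{xy}\rangle=\langle(H_y-H_{yx})s_{yx},s_{yx}\rangle .$$
Summing over ordered pairs, we obtain
\begin{equation}\label{cancel}
\sum_{x\sim y}\Big(\langle(H_x-H_{xy})s_{xy},s_{xy}\rangle-\langle H_{xy}t_{xy},t_{xy}\rangle\Big)=0 .
\end{equation}
On the other hand, using \eqref{rec2} again and $s_x=s_{xy}+t_{xy}$,
\begin{align*}
\norm{f(x)}^2&=\langle R_x^2s_x,s_x\rangle=\sum_{y\sim x}\Big(\langle H_xs_{xy},s_x\rangle-\langle H_{xy}s_x,s_x\rangle\Big)\\
&=\sum_{y\sim x}\Big(\langle(H_x-H_{xy})s_{xy},s_{xy}\rangle-\langle H_{xy}t_{xy},t_{xy}\rangle+\Re\langle(H_x-2H_{xy})s_{xy},t_{xy}\rangle\Big).
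\end{align*}
We sum over $x$ and use \eqref{cancel}. The remaining terms are those of \eqref{sumrule}.
\end{proof}

\subsection{Deleting an edge}

In this subsection we work under the hypotheses of Theorem \ref{main}. We set $\eta=\eps/(4J)$ and $\tau=(1+\eps)^{-n}$, so that \eqref{hyp} reads
\begin{equation}\label{hyp2}
80\,n\tau\leq\eta\eps^3 .
\end{equation}
Since $\rho\leq1$, we have $(\rho/t)^n\leq\tau$ whenever $t\geq\rho+\eps$. All the statements below hold for every value of the $U_{xy}$.

\begin{lemma}\label{local}
Let $e=\{x,y\}$ be an edge and $q$ a polynomial of degree at most $n$. Identifying $x,y$ with $\tilde x,\tilde y$, we have
$$\Pi_eq(A^e)\Pi_e=\big(\Pi_{\tilde e}\,q(\widetilde A^e)\,\Pi_{\tilde e}\big)\otimes I_d .$$
Moreover $\norm{\Pi_e(A^e)^n\Pi_e}\leq\rho^n$ and $\norm{\Pi_eA^n\Pi_e}\leq\rho^n$.
\end{lemma}

\begin{proof}
We expand the powers as sums over walks with at most $n$ steps. By the girth assumption, such a walk from $x$ to $x$ or from $y$ to $y$ is contractible, and such a walk from $x$ to $y$ is homotopic to $e$. These walks thus correspond bijectively to walks between the endpoints of $\tilde e$, with $U_\gamma=1$ and $U_\gamma=U_{xy}$ respectively. The lifted walks cannot cross another lift of $e$: they would have to go there and come back, and distinct lifts of $e$ are at distance at least $n+1$. This gives the first identity. It also shows that $\Pi_eA^n\Pi_e$ is conjugate to $(\Pi_{\tilde e}\widetilde A^n\Pi_{\tilde e})\otimes I_d$ by the unitary $\mathrm{diag}(I_d,\pi(U_{yx}))$. The norm bounds follow.
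\end{proof}

As in the work of Brooks and Lindenstrauss \cite{BL}, large girth forces eigenvectors to spread out. Hence one edge has little influence on the outliers.

\begin{lemma}\label{compare}
If $t\geq\rho+\eps$, then $\NN_e(t)\leq\NN(t-\eta)$ and $\NN(t)\leq\NN_e(t-\eta)$.
\end{lemma}

\begin{proof}
Let $v$ be a unit vector in the range of $Q=\1_{(t,\infty)}(A^e)$. Since $n$ is even, $Q\leq(A^e/t)^n$, and Lemma \ref{local} gives
$$|\langle B_ev,v\rangle|\leq\norm{\Pi_ev}^2\leq\norm{\Pi_eQ\Pi_e}\leq\tau\leq\eta .$$
Thus $\langle Av,v\rangle>t-\eta$, and the first inequality follows from the min-max principle. For the second one, exchange $A$ and $A^e$.
\end{proof}

The next lemma shows that the amplitudes $\psi_{xy}$ and $\psi_{yx}$ can be read from the outliers of $A^e$.

\begin{lemma}\label{amplitude}
Let $\theta\geq\rho+\eps$ and $Q_e=\1_{(\theta,\infty)}(A^e)$. Suppose that $Af=\lambda f$ with $f\neq0$ and $\lambda\geq\theta+\eta$. Let $\psi_e$ be the function supported on $e=\{x,y\}$ with values $\psi_{xy}$ at $x$ and $\psi_{yx}$ at $y$. Then
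$$\norm{\Pi_eQ_ef-\psi_e}\leq\frac{\eps^3}{40}\norm{\Pi_ef}.$$
\end{lemma}

\begin{proof}
Let $F(t)=(\lambda-t)^{-1}$ for $t\leq\theta$, and $F(t)=0$ for $t>\theta$. From $(\lambda-A^e)f=B_ef$ we get $(1-Q_e)f=F(A^e)B_ef$. Therefore, with $\hat g=\mathrm{diag}(g_{xy},g_{yx})\otimes I_d$,
$$\Pi_eQ_ef=\Pi_ef-\Pi_eF(A^e)\Pi_e\,B_ef,\qquad\psi_e=\Pi_ef-\hat g\,B_ef .$$
As $\norm{B_ef}\leq\norm{\Pi_ef}$, it is enough to prove that $\norm{\Pi_eF(A^e)\Pi_e-\hat g}\leq\eps^3/40$.

Let $q(t)=\sum_{j<n}t^j\lambda^{-j-1}$. If $t\leq\theta$, then
$$|F(t)-q(t)|=\frac{(t/\lambda)^n}{\lambda-t}\leq\frac1\eta\Big(\frac t\theta\Big)^n .$$
If $t>\theta$, then $|F(t)-q(t)|=q(t)\leq n\theta^{-1}(t/\theta)^n$, and $\theta\geq\eta$. Hence
$$\pm(F-q)(A^e)\leq\frac n\eta\Big(\frac{A^e}\theta\Big)^n,$$
and Lemma \ref{local} yields $\norm{\Pi_e(F-q)(A^e)\Pi_e}\leq n\tau/\eta$.

On the tree, the spectrum of $\widetilde A^e$ lies in $[-\rho,\rho]$. So $F(\widetilde A^e)=(\lambda-\widetilde A^e)^{-1}$ and $\Vert(F-q)(\widetilde A^e)\Vert\leq\tau/\eta$. The compression of this resolvent to $\tilde e$ is $\mathrm{diag}(g_{xy},g_{yx})$. The compressions of $q(A^e)$ and $q(\widetilde A^e)\otimes I_d$ agree by Lemma \ref{local}. The norm that we want is thus at most $2n\tau/\eta$, and we conclude with \eqref{hyp2}.
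\end{proof}

\subsection{Counting the outliers}

The estimates of this subsection are of a classical kind, see \cite{SX,GHSSV}. We prove them because it matters that the exponents do not depend on the graph.

For a closed walk $\gamma$, let $\omega_\gamma$ be $|V|^{-1}$ times the product of the norms $\norm{a_{xy}}$ along $\gamma$. By \eqref{normal}, the $\omega_\gamma$ of the closed walks with $\ell$ steps add up to at most $1$. We write $\chi_\pi$ for the character of $\pi$.

\begin{lemma}\label{count}
Let $\ell$ be even and $\eps>0$. The number of eigenvalues of $A_\pi$ of modulus larger than $\rho+\eps$ is at most
$$dD\Big((1+\eps)^{-\ell}+\eps^{-\ell}\sum_\gamma\omega_\gamma\frac{|\chi_\pi(U_\gamma)|}d\Big),$$
where $\gamma$ runs over the non-contractible closed walks with $\ell$ steps.
\end{lemma}

\begin{proof}
In the expansion of $\tr A_\pi^\ell$, the contractible walks contribute $d\sum_x\tr\widetilde A^\ell(\tilde x,\tilde x)\leq dD\rho^\ell$. Any other walk contributes at most $D\omega_\gamma|\chi_\pi(U_\gamma)|$ in modulus. Divide by $(\rho+\eps)^\ell$, which is at least $\eps^\ell$ and at least $(1+\eps)^\ell\rho^\ell$.
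\end{proof}

For such a walk, $U_\gamma$ is a nontrivial reduced word of length at most $\ell$ in independent Haar elements.

\begin{lemma}\label{words}
Let $w$ be a nontrivial reduced word of length at most $\ell$, in any number of letters, evaluated at independent Haar elements of $G$.
\begin{itemize}
\item If $G=\PSL$ with $p$ odd, then $\P(w=1)\leq4\ell/(p-1)$.
\item If $G=\SU$, then $\E|\chi_{\pi_d}(w)|/d\leq C\ell\,d^{-1/(3\ell)}$ for an absolute constant $C$.
\end{itemize}
\end{lemma}

\begin{proof}
For the first point, lift the letters to uniform elements of $\mathrm{SL}_2(\mathbb F_p)$. Except with probability $\ell/(p+1)$, all of them have a nonzero lower left entry. Conditionally on this, they are of the form
$$\begin{pmatrix}1+ab&a+c+abc\\ b&1+bc\end{pmatrix},$$
with $(a,b,c)$ independent and uniform in $\mathbb F_p\times\mathbb F_p^*\times\mathbb F_p$. The upper right entry of $w$ is a polynomial of degree at most $3\ell$ in these parameters.

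This polynomial is not zero. Otherwise, by Zariski density and invariance under conjugation, $w$ would take only scalar values on $\mathrm{SL}_2$ over every field of characteristic $p$. Then $w^2$ would be a law of $\mathrm{SL}_2(\mathbb F_p[t])$, which contains non-abelian free groups. By the Schwartz--Zippel lemma, the polynomial vanishes with probability at most $3\ell/(p-1)$.

For the second point, view $\SU$ as the unit quaternions, so that $|\chi_{\pi_d}(U)|\leq\min(d,|\Im U|^{-1})$. Write the letters as $z_j/|z_j|$, with $z_j$ standard Gaussian in $\mathbb R^4$, and let $k\leq\ell$ be the length of $w$. Let $w(z)$ be the product obtained by replacing letters by $z_j$ and their inverses by $\bar z_j$.

Since $\SU$ contains free groups, some imaginary coordinate $T$ of $w(z)$ is a nonzero homogeneous polynomial of degree $k$ with integer coefficients. Its projection on the Hermite polynomials of degree $k$ has norm at least $1$, so $\E T^2\geq1$. The Carbery--Wright inequality \cite{CW} then gives $\P(|T|\leq t)\leq Ckt^{1/k}$ for all $t>0$. If $|z_j|\leq s$ for all $j$, then $|\Im w|\geq|T|s^{-k}$. Taking $s=d^{1/(6\ell)}$, we get
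$$\P\big(|\Im w|\leq d^{-1/2}\big)\leq C\ell s\,d^{-1/(2\ell)}+4\ell s^{-2}=(C+4)\ell\,d^{-1/(3\ell)} .$$
Outside this event, $|\chi_{\pi_d}(w)|/d\leq d^{-1/2}$.
\end{proof}

\section{Proof of Theorem \ref{main}, the main result}\label{proofmain}

\subsection{Overview of the proof}

By Proposition \ref{identity}, an outlying eigenvector must be correlated with the unitaries $\pi(U_{xy})$, through the pairing of $\psi_{xy}$ with $\psi_{yx}$. By Lemma \ref{amplitude}, these two amplitudes come from the outliers of $A^e$, which are independent of $U_{xy}$. Deleting an edge to gain independence is the cavity method \cite{AAT}.

If $A^e$ has only $K\ll d$ outliers, then $\pi(U_{xy})$ has almost no correlation with the space that they span. This is the second moment computation behind quasirandom groups \cite{Gow}. Hence the number of outliers of $A$ is in fact of order $K^2/d$, at a slightly higher threshold. The cost in the threshold is exponentially small in the girth, so the argument can be repeated many times.

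\subsection{Proof of Theorem \ref{main}}

We keep the notation $\eta=\eps/(4J)$. For $K>0$, we set $\beta=16\eps^{-4}D^4K/d$ and
$$Y_K(t,s)=\E\big[\NN(t)\,\1_{\NN(s)\leq K}\big].$$

\begin{prop}\label{step}
If $s\geq\rho+\eps$ and $t\geq s+2\eta$, then
$$Y_K(t,s)\leq\beta\min\big(K,\ Y_K(t-2\eta,s+2\eta)\big).$$
\end{prop}

\begin{proof}
Let $\theta=t-\eta$ and $Q_e=\1_{(\theta,\infty)}(A^e)$. Let $f$ be a unit eigenvector of $A$ with eigenvalue $\lambda>t$.

We replace $\psi_{xy}$ and $\psi_{yx}$ in \eqref{sumrule} by $(Q_ef)(x)$ and $(Q_ef)(y)$, where $e=\{x,y\}$. By Lemmas \ref{green} and \ref{amplitude},
$$\norm{\psi_e}\leq2\eps^{-1}\norm{\Pi_ef},\qquad\norm{\Pi_eQ_ef}\leq3\eps^{-1}\norm{\Pi_ef}.$$
The term indexed by $(x,y)$ therefore changes by at most
$$\frac{2\norm{a_{xy}}}{\eps^2}\cdot\frac{\eps^3}{40}\cdot\frac5\eps\norm{\Pi_ef}^2=\frac14\norm{a_{xy}}\big(\norm{f(x)}^2+\norm{f(y)}^2\big).$$
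By \eqref{normal}, these errors add up to at most $1/2$.

For $1\leq i,j\leq M$, define
$$Z_{xy}^{ij}=Q_e\big(E_{xy}\otimes E_{ij}\otimes\pi(U_{xy})\big)Q_e .$$
These operators do not depend on $\lambda$, and there are at most $D^2$ of them. The entries of $\Theta_{xy}$ are bounded by $2\eps^{-2}$, so
$$\frac12\leq\frac2{\eps^2}\sum_{x\sim y}\sum_{i,j}\big|\langle Z^{ij}_{xy}f,f\rangle\big| .$$
We apply the Cauchy--Schwarz inequality, and then sum over an orthonormal family of $\NN(t)$ such eigenvectors. This gives
\begin{equation}\label{hs}
\NN(t)\leq16\eps^{-4}D^2\sum_{x\sim y}\sum_{i,j}\tr\big((Z_{xy}^{ij})^*Z_{xy}^{ij}\big).
\end{equation}

Let $Q^{x,i}\in\M_d(\C)$ be the diagonal block of $Q_e$ with index $(x,i)$. The trace in \eqref{hs} equals $\tr\big(Q^{x,i}\pi(U_{xy})Q^{y,j}\pi(U_{xy})^*\big)$. Let $\E_e$ denote integration over $U_{xy}$ alone. Since $Q_e$ does not depend on $U_{xy}$, formula \eqref{schur} gives
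\begin{equation}\label{square}
\sum_{i,j}\E_e\tr\big((Z_{xy}^{ij})^*Z_{xy}^{ij}\big)=\frac1d\sum_{i,j}\tr Q^{x,i}\,\tr Q^{y,j}\leq\frac{(\rk Q_e)^2}d=\frac{\NN_e(\theta)^2}d .
\end{equation}

The event $\Omega_e=\{\NN_e(s+\eta)\leq K\}$ does not depend on $U_{xy}$ either. By Lemma \ref{compare},
$$\{\NN(s)\leq K\}\subset\Omega_e\subset\{\NN(s+2\eta)\leq K\}.$$
Multiplying \eqref{hs} by $\1_{\NN(s)\leq K}$ and using \eqref{square}, we get
$$Y_K(t,s)\leq\frac{16\eps^{-4}D^4}d\max_e\E\big[\NN_e(\theta)^2\,\1_{\Omega_e}\big].$$
On $\Omega_e$ we have $\NN_e(\theta)\leq K$, because $\theta\geq s+\eta$. We use this for one of the two factors $\NN_e(\theta)$. The other is bounded by $K$, and also by $\NN(t-2\eta)$ according to Lemma \ref{compare}. The two bounds follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The probability that we want is at most $Y_K(\rho+2\eps,\rho+\eps)$. We apply Proposition \ref{step} $J$ times. Each application reduces $t-s$ by $4\eta=\eps/J$, so the condition $t\geq s+2\eta$ holds at every step. We obtain
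$$Y_K(\rho+2\eps,\rho+\eps)\leq\beta^J\,Y_K\Big(\rho+\frac{3\eps}2,\rho+\frac{3\eps}2\Big)\leq\beta^JK .$$

For the second bound we may assume that $\beta\leq1/4$. For $0\leq j\leq J$, set
$$t_j=\rho+\eps+2j\eta,\qquad\beta_j=\beta^{(3/2)^j},\qquad K_j=\frac{\eps^4d\,\beta_j}{16D^4},$$
so that $K_0=K$. By Markov's inequality and Proposition \ref{step},
$$\P\big(\NN(t_j)\leq K_j,\ \NN(t_{j+1})>K_{j+1}\big)\leq\frac{\beta_jK_j}{K_{j+1}}=\sqrt{\beta_j}.$$
If $(3/2)^J\geq\log_2d$, then $\beta_J\leq d^{-2}$ and $K_J<1$. As $t_J\leq\rho+2\eps$, the probability that we want is at most
$$\sum_{j\geq0}\sqrt{\beta_j}\leq\sqrt\beta\,\sum_{j\geq0}2^{1-(3/2)^j}\leq3\sqrt\beta .\qedhere$$
\end{proof}

\section{Proof of Corollaries}\label{proofcor}

Theorem \ref{main} applies to $-A_\pi$ as well, so it controls both ends of the spectrum.

\subsection{Proof of Theorem \ref{psl}}

Let $\eps=20\ln n/n$. We may assume that $\eps\leq1/2$, since $\norm{A_\pi}\leq1$. Let $J=\lceil48\eps^{-2}\rceil\leq49\eps^{-2}$. Since $(1+\eps)^{-n}\leq e^{-\eps n/2}=n^{-10}$ and $\eps\geq20/n$, condition \eqref{hyp} holds.

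The group $\PSL$ has at most $p$ nontrivial irreducible representations, and their dimensions lie between $(p-1)/2$ and $p+1$. The centralizer of an element $h\neq1$ has order at most $p+1$. Hence $|\chi_\pi(h)|\leq\sqrt{p+1}$, and $|\chi_\pi(h)|/d\leq3p^{-1/2}$.

Let $\ell$ be the largest even integer with $\eps^{-\ell}\leq p^{1/4}$. Then $\frac\eps4\ln p-2\leq\ell\leq\ln p$, and so $(1+\eps)^{-\ell}\leq3p^{-\eps^2/8}$. By Lemma \ref{words} and Markov's inequality, with probability at least $1-5p^{-1/2}\ln p$,
$$\sum_\gamma\omega_\gamma\1_{U_\gamma=1}\leq p^{-1/2},$$
the sum being over non-contractible closed walks with $\ell$ steps. This event does not depend on $\pi$. When it holds, Lemma \ref{count} shows that for every nontrivial irreducible $\pi$, the number of eigenvalues of $A_\pi$ of modulus larger than $\rho+\eps$ is at most
$$dD\big(3p^{-\eps^2/8}+4p^{-1/4}\big)\leq K:=7dDp^{-\eps^2/8}.$$

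The assumption on $p$ gives $p^{\eps^2/16}\geq(nD)^{25}\geq112\eps^{-4}D^5$. Hence
$$\beta=112\eps^{-4}D^5p^{-\eps^2/8}\leq p^{-\eps^2/16},\qquad K\leq d\leq p+1,\qquad K\beta^J\leq(p+1)p^{-3}.$$
We sum the first bound of Theorem \ref{main} over $\pi$ and over the two ends of the spectrum. The probability that $\norm{A_\pi}>\rho+2\eps$ for some $\pi$ is at most $5p^{-1/2}\ln p+4/p\leq6p^{-1/2}\ln p$. \qed

\subsection{Proof of Theorem \ref{strong}}

The lower bound is deterministic. Choose a finitely supported unit vector $v$ with $\norm{P(u)v}\geq\norm{P(u)}-\eps$, and a unit vector $\xi\in\C^V\otimes\C^d$ supported on one point of $V$. On any given ball of $\F_r$, the map $\delta_w\mapsto w(W^\pi)\xi$ is an isometry once the girth is large enough, and it intertwines the generators. So $\norm{P(W^\pi)}\geq\norm{P(u)}-\eps$.

For the upper bound, Theorem \ref{pisier} reduces us to finitely many polynomials of degree one. Replacing each of them by its self-adjoint dilation and rescaling, we only have to consider
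$$L(u)=c_0\otimes1+\sum_{i=1}^r\big(c_i\otimes u_i+c_i^*\otimes u_i^*\big),\qquad c_0=c_0^*,\qquad\norm{c_0}+2\sum_i\norm{c_i}\leq1 .$$
When the girth is at least $3$, the Schreier graph of $\sigma$ is simple. Then $L(W^\pi)$ is of the form \eqref{model}, with $a_{xx}=c_0$ and $a_{\sigma_i(x),x}=c_i$. The universal cover of each component is the Cayley tree, so $\rho=\norm{L(u)}$. The first point now follows from Theorem \ref{psl}.

For $\SU$, fix $\eps\in(0,1/2]$ and let $J$ be the least integer with $(3/2)^J\geq\log_2d$. Since $J=O(\ln\ln d)$, the assumption on the girth gives \eqref{hyp} for large $d$. Take $\ell$ even and equivalent to $(\ln d)^{2/5}$. By Lemmas \ref{count} and \ref{words}, the expected number of eigenvalues of modulus larger than $\rho+\eps$ is at most
$$dD\Big((1+\eps)^{-\ell}+C\ell\eps^{-\ell}d^{-1/(3\ell)}\Big)\leq d\exp\big(-2c(\ln d)^{2/5}\big)$$
for large $d$, where $c>0$ depends only on $\eps$. Here we used that $\ln D=O((\ln d)^{1/3})$. With probability tending to $1$, this number is thus at most $K=d\exp(-c(\ln d)^{2/5})$. The corresponding $\beta$ tends to $0$, and the second bound of Theorem \ref{main} concludes the proof. \qed

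\subsection{Proof of Corollary \ref{normalsub}}

We treat $P$ together with $P_0=\sum_i(u_i+u_i^*)$, and assume that $\eps$ is small. Since $\norm{P_0(u)}=2\sqrt{2r-1}<2r$, a finite action which satisfies the required bound for $P_0$ on $\ell_0^2$ is transitive.

By Proposition \ref{base}, choose an action $\sigma$ on a set $V$ which satisfies the bound for $P$ and $P_0$, and whose girth is large enough for Theorem \ref{strong}. Let $\Lambda$ be the stabilizer of a point $o\in V$. With $G=\PSL$, let the $i$-th generator act on $V\times G$ by
$$(x,h)\mapsto(\sigma_i(x),U_{i,x}h).$$
This action commutes with right multiplication by $G$. The group $\Lambda$ acts on the fibre over $o$ through a homomorphism $\Lambda\to G$. This homomorphism is uniformly distributed, as one sees by conditioning on the $U_{i,x}$ along a spanning tree. Its kernel is the stabilizer of $(o,1)$.

The representation $\ell^2_0(V\times G)$ is the direct sum of $\ell^2_0(V)$ and of copies of the $W^\pi$ with $\pi$ nontrivial and irreducible. By Theorem \ref{strong}, the bound holds for $P$ and $P_0$ with probability tending to $1$. The action is then transitive, so the homomorphism is onto and \eqref{temp} holds.

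For the last statement, suppose that elements $U'_{i,x}$ of a finite group $G'$ have been chosen so that the bounds hold on $\ell^2_0(V\times G')$, and let $\varsigma$ be the regular representation of $G'$. The orthogonal complement of $\ell^2(V\times G')$ in $\ell^2(V\times G'\times G)$ is a sum of copies of the $W^{\varsigma\otimes\pi}$, with $\pi$ nontrivial. On these spaces, each linear factor in the proof of Theorem \ref{strong} is of the form \eqref{model}, with the weight $a_{xy}\otimes\varsigma(U'_{xy})$. This weight satisfies \eqref{normal}. It has the same $\rho$, because unitary factors can be conjugated away on a tree.

Only $D$ has changed, so Theorem \ref{psl} applies with the same girth once $p$ is large. By Lemma \ref{words}, we can also arrange that a given nontrivial element of $\Lambda$ is not in the new kernel. We iterate, enumerating the elements of $\Lambda$. \qed

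\subsection{Proof of Corollary \ref{surface}}

Write $S=\Gamma\backslash\mathbb H$, and let $\Omega$ be a bounded fundamental domain. For a unitary representation $\varrho$ of $\Gamma$, the heat operator at time $1$ on the associated flat bundle is
$$\sum_{\gamma\in\Gamma}h_\gamma\otimes\varrho(\gamma).$$
Here $h_\gamma$ is the operator on $L^2(\Omega)$ whose kernel is the heat kernel of $\mathbb H$ evaluated at $(z,\gamma z')$. These operators are compact, and $\sum_\gamma\norm{h_\gamma}<\infty$ by Gaussian decay. For the regular representation we recover the heat operator of $\mathbb H$, whose norm is $e^{-1/4}$.

Let $\delta>0$. Truncating the sum and compressing to a subspace of finite dimension, we find a matrix $z$ over $\C[\Gamma]$ such that $\norm{\varrho(z)}$ is within $\delta$ of the norm of the heat operator, for every $\varrho$. By Theorem \ref{limit} there is $\varphi:\Gamma\to\F_2$ with $\norm{\varphi(z)}_{\ell^2(\F_2)}\leq e^{-1/4}+2\delta$.

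Apply Corollary \ref{normalsub} to $P=\varphi(z)$ with accuracy $\delta$. Through $\varphi$, the group $\Gamma$ acts on $\F_2/\Lambda$ and on $\F_2/\Lambda'$. Let $S'$ and $S_p$ be the corresponding covers of $S$. The group $\Lambda/\Lambda'=\PSL$ acts freely on $S_p$ by isometries, with quotient $S'$.

On the orthogonal complement of the functions lifted from $S$, the heat operator of $S_p$ has norm at most $e^{-1/4}+4\delta$. For small $\delta$ this is less than $e^{-(1/4-\eps)}$. So there is no new eigenvalue in $[0,1/4-\eps)$, and in particular $S_p$ is connected.

For the last statement, take $S$ with $\lambda_1\geq1/4-\eps$, which exists by \cite{HM}. The genus $g$ of $S_p$ satisfies $g-1=|\PSL|\,(g'-1)$, where $g'$ is the genus of $S'$. \qed

\subsection{Proof of Corollary \ref{graphs}}

Choose $n$ even with $40\Delta\ln n/n\leq\eps$. By Proposition \ref{base}, fix a $\Delta$-regular graph $X$ of girth at least $n+2$ which satisfies the required eigenvalue bound. We take $a_{xy}=1/\Delta$ on the edges and $a_{xx}=0$, so that $\rho=2\sqrt{\Delta-1}/\Delta$.

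Consider the cover of $X$ with vertex set $V\times\PSL$, in which $(y,h)$ is joined to $(x,U_{xy}h)$. The group $\PSL$ acts on it freely on the right, with $|V|$ orbits. Its eigenvalues are those of $X$ and those of the $\Delta A_\pi$ with $\pi$ nontrivial. By Theorem \ref{psl}, the eigenvalue bound holds with probability tending to $1$.

A cycle of length $\ell$ in the cover projects to a non-backtracking closed walk $\gamma$ in $X$ with $U_\gamma=1$. There are at most $|V|\Delta(\Delta-1)^{\ell-1}$ such walks. By Lemma \ref{words}, the probability that the cover has a cycle of length at most $(1-\eps)\log_{\Delta-1}p$ is $O(p^{-\eps}\ln p)$. Since $N\leq|V|p^3$, the girth bound follows for large $p$.

Finally, there are at most $p^{3|E|}$ choices for the $U_{xy}$, and $|E|$ does not depend on $p$. Both properties can be tested in polynomial time, so an exhaustive search finds a suitable cover. \qed

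\end{document}
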